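\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\title{A nearly optimal bound for the extremal number of tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
S\'os and Verstra\"ete raised the following problem: how many edges can an $r$-uniform hypergraph on $n$ vertices have if it contains no tight cycle? For $r\ge3$, a construction of B.~Janzer has $\Omega(n^{r-1}\log n/\log\log n)$ edges, and Letzter proved an upper bound of $O(n^{r-1}(\log n)^5)$.

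We prove an upper bound of $O(n^{r-1}\log n\log\log n)$, so the answer is $n^{r-1}(\log n)^{1+o(1)}$ for every $r\ge3$. For $r=3$, the same bound forces tight cycles of both parities, and hence triangulations of both the cylinder and the M\"obius strip. We also improve the bounds for blow-ups of cycles and of clique subdivisions in graphs. The main step is a differential inequality which shows that, in a suitable expander, almost all pairs of $(r-1)$-sets are joined by a tight path through a random set of vertices.
\end{abstract}

\section{Introduction}

A graph on $n$ vertices with no cycle has at most $n-1$ edges. This observation is the starting point of the extremal theory of cycles, which asks how many more edges are needed to force a cycle of a given length, as in the theorem of Bondy and Simonovits~\cite{BS}, or a cycle with additional structure. We refer to~\cite{V} for a survey. For hypergraphs, even the counterpart of the first observation has turned out to be difficult.

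A \emph{tight cycle} of length $\ell>r$ in an $r$-uniform hypergraph, or \emph{$r$-graph}, is a cyclic sequence of $\ell$ distinct vertices in which every $r$ consecutive vertices form an edge. Let $f_r(n)$ be the largest number of edges in an $n$-vertex $r$-graph with no tight cycle. Taking all edges through one vertex shows that $f_r(n)\ge\binom{n-1}{r-1}$. S\'os and, independently, Verstra\"ete conjectured that this is optimal for large $n$ (see~\cite{MPS,V}). Huang and Ma~\cite{HM} disproved the conjecture for $r\ge 3$ by a constant factor. B.~Janzer~\cite{BJ} then showed that even the order of magnitude is different:
\begin{equation}\label{eq:lower}
f_r(n)=\Omega\left(n^{r-1}\frac{\log n}{\log\log n}\right)\qquad\text{for every } r\ge3.
\end{equation}
In the other direction, Sudakov and Tomon~\cite{ST} proved that $f_r(n)\le n^{r-1}e^{O(\sqrt{\log n})}$, and Letzter~\cite{L} improved this to $O(n^{r-1}(\log n)^5)$. In this paper we determine the power of the logarithm.

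\begin{theorem}\label{thm:main}
For every $r\ge3$ there is a constant $C$ such that every $r$-graph with $n\ge r$ vertices and at least $Cn^{r-1}\log n\log\log n$ edges contains a tight cycle.
\end{theorem}

By \eqref{eq:lower}, this is best possible up to a factor of $O((\log\log n)^2)$. In particular,
\[
f_r(n)=n^{r-1}(\log n)^{1+o(1)}.
\]

We prove a stronger statement, which depends only on the size of the shadow and also controls the length of the cycle modulo a given number. A \emph{face} of an $r$-graph is a set of $r-1$ vertices contained in an edge. In an $r$-partite $r$-graph the length of every tight cycle is divisible by $r$, so these are the only lengths we can hope to find.

\begin{theorem}\label{thm:residues}
For every $r\ge3$ there is a constant $C$ such that the following holds for all integers $m\ge1$ and $a$. Every non-empty $r$-graph with $N$ faces and at least $CmN\log N\log\log N$ edges contains a tight cycle of length $rk$ for some $k\equiv a\pmod m$.
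\end{theorem}

Theorem~\ref{thm:main} follows by taking $m=1$, since $N\le n^{r-1}$. The linear dependence on $m$ cannot be improved. Indeed, for $a=0$ the cycle contains $m$ disjoint edges, while the $r$-graph formed by all $r$-sets meeting a fixed set of $m-1$ vertices does not.

Our starting point was the theorem of Brada\v{c}, Methuku and Sudakov~\cite{BMS} that $O(n^{3/2})$ edges in a graph force a cycle with all diagonals. They compare their problem with two others, and our method applies to both. The first is to find a triangulated cylinder or M\"obius strip in a $3$-graph, which was studied by Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ} and by Tomon~\cite{T}. A $3$-uniform tight cycle of length at least six triangulates the cylinder or the M\"obius strip according to whether its length is even or odd. Thus Theorem~\ref{thm:residues} with $m=2$ gives both surfaces, triangulated by tight cycles, from $O(n^2\log n\log\log n)$ edges.

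The second problem concerns blow-ups. In the \emph{$r$-blow-up} of a graph, the vertices become disjoint sets of size $r$ and the edges become copies of $K_{r,r}$. Jiang and Newman~\cite{JN} asked how many edges force the blow-up of some cycle. A random graph shows that $\Omega(n^{2-1/r})$ edges are necessary, and O.~Janzer~\cite{OJ} proved that $O(n^{2-1/r}(\log n)^{7/r})$ edges suffice. For blow-ups of clique subdivisions, Jiang, Letzter, Methuku and Yepremyan~\cite{JLMY} obtained the bound $n^{2-1/r}(\log n)^{60/r}$. We reduce both powers of the logarithm to $1/r+o(1)$.

\begin{theorem}\label{thm:blowup}
For all $r\ge2$ and $t\ge3$ there is a constant $C$ such that every graph with $n\ge3$ vertices and at least $Cn^{2-1/r}(\log n\log\log n)^{1/r}$ edges contains the $r$-blow-up of a subdivision of $K_t$. In particular, it contains the $r$-blow-up of a cycle.
\end{theorem}

\textbf{Related results.} The idea of finding tight cycles by passing to an $r$-partite expander is due to Sudakov and Tomon~\cite{ST} and was refined by Letzter~\cite{L}. These proofs grow paths step by step, and they need the degrees to be large enough that the vertices already used have little effect on the expansion. As the expansion is only of order $1/\log n$ and the paths have polylogarithmic length, this costs several logarithmic factors.

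The closest argument to ours is that of Alon, Buci\'c, Sauermann, Zakharov and Zamir~\cite{ABSZZ}, who proved that average degree $C\log n\log\log n$ forces a rainbow cycle in a properly edge-coloured graph. They split the colours randomly into two halves and show that each half suffices to reach most of an expander by rainbow paths. We follow this plan, with vertices in the role of colours. We also borrow their distinction between edges whose colour is not yet available and edges whose colour has already been used. The new difficulty is that the end of a tight path is a set of $r-1$ vertices, which are themselves colours, so a single unavailable vertex can block almost all the paths found so far. We overcome this by a truncation which leads to an inequality between expectations. No concentration estimate and no bound on the lengths of the paths is needed.

\textbf{Notation.} Logarithms are natural unless a base is shown. For an $r$-graph $G$, we write $e(G)$ for its number of edges and $\partial G$ for its set of faces, and we call $G$ non-empty if it has an edge. For a set $U$ and a vertex $v$, we write $U+v=U\cup\{v\}$ and $U-v=U\setminus\{v\}$. A \emph{$p$-random} subset contains each element independently with probability $p$.

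\textbf{Organisation of the paper.} Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:expansion} introduces the expanders we use. In Section~\ref{sec:proof} we prove our main lemma and deduce Theorems~\ref{thm:residues} and~\ref{thm:blowup}. Section~\ref{sec:concluding} discusses what remains open.

\section{Overview of the proof}\label{sec:overview}

We may assume that our $r$-graph is $r$-partite. A tight path moves from face to face, and each move \emph{adds} one vertex and \emph{drops} the oldest one. This defines a digraph on the faces, in which each edge of the $r$-graph gives a directed cycle through its $r$ faces. Consequently, whenever an edge has faces both inside and outside a set $S$, it gives an arc leaving $S$. By passing to a subgraph with $N$ faces, we can ensure that every set $S$ has $\Omega(K|S|\log(N/|S|))$ outgoing arcs, where $K$ is at least a large multiple of $\log\log N$.

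Our main lemma, Lemma~\ref{lem:main}, says that in such a subgraph a given face is likely to be joined to almost all faces by tight paths whose interior vertices lie in a random set. Given this, we split the vertices into two random halves and choose two random faces. We go from the first face to the second through one half and return through the other, which produces a tight cycle.

To prove the lemma, let $R(U)$ be the set of faces that can be reached from a fixed face through a set $U$. Consider an arc $Q\to P$ which leaves $R(U)$, adds $v$ and drops $u$. Apart from a negligible exception, there are only two reasons why we may fail to reach $P$. Either every path to $Q$ already uses $v$, so that deleting $v$ from $U$ loses $Q$, or $u$ is missing from $U$ and inserting it gains $P$. In both cases, the arc witnesses that $R(U)$ is sensitive to one vertex. For a $p$-random set $U$, the total sensitivity is a derivative with respect to $p$. Expansion should therefore force $R(U)$ to grow quickly as $p$ increases.

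Growth of $\E|R(U)|$ alone is not enough, since this expectation may be dominated by rare events. We would like to follow $\log|R(U)|$ instead. However, almost all faces of $R(U)$ could have the same oldest vertex $u\notin U$. Inserting $u$ would then cause one large jump, which the logarithm would mostly ignore.

We therefore measure progress by the number $\ell(U)$ of reached faces that are \emph{contained} in $U$, and apply expansion to the truncated set
\[
S_\tau(U)=\{Q\in R(U):\ell(U\cup Q)\le\tau\}.
\]
If $\ell(U)\le\tau$, this set contains all the faces counted by $\ell(U)$. The truncation creates new outgoing arcs, but each of them witnesses a vertex whose insertion takes $\ell$ past $\tau$, which is also progress. Moreover, replacing $U$ by $U\cup Q$ amounts to conditioning on an event of constant probability. It follows that, as $p$ increases, the expected time for which $\ell(U)$ stays near $N/2^i$ while $R(U)$ misses many faces is $O(1/(K(i+1)))$. The sum over $i$ is $O(\log\log N/K)$, which is small.

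\section{Expansion}\label{sec:expansion}

As in the work of Koml\'os and Szemer\'edi~\cite{KS}, we obtain expansion by maximising a suitable density. Throughout this section $r\ge3$, so a non-empty $r$-graph has at least three faces.

\begin{defn}[$K$-maximal $r$-graphs]
For a non-empty $r$-graph $G$, let
\[
\kappa(G)=\frac{e(G)}{|\partial G|\log|\partial G|}.
\]
We call $G$ \emph{$K$-maximal} if $\kappa(G)=K$ and $\kappa(G')\le K$ for every non-empty subgraph $G'$ of $G$.
\end{defn}

By maximising $\kappa$, we see that every non-empty $r$-graph $H$ has a $K$-maximal subgraph for some $K\ge\kappa(H)$.

\begin{lemma}\label{lem:expansion}
Let $G$ be a $K$-maximal $r$-graph with $N$ faces.
\begin{itemize}
\item[$\mathrm{(i)}$] Every face lies in at least $K$ edges, and $N\ge K$.
\item[$\mathrm{(ii)}$] Let $A$ be a possibly empty set of vertices and let $v\notin A$. Among the faces containing $A$, a proportion of at most $r/K$ contain $v$.
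\item[$\mathrm{(iii)}$] Let $N^{-2}\le\sigma\le1$, and let $\mathcal A,\mathcal B\subseteq\partial G$ satisfy $|\mathcal A|\le\sigma N$ and $|\mathcal B|\le(1-\sigma)N$. Then at least $\frac12K\sigma N\log(1/\sigma)$ edges have both a face outside $\mathcal A$ and a face outside $\mathcal B$ (possibly the same face).
\end{itemize}
\end{lemma}

\begin{proof}
For $\mathcal A\subseteq\partial G$, let $e(\mathcal A)$ be the number of edges all of whose faces belong to $\mathcal A$. By maximality, $e(\mathcal A)\le K|\mathcal A|\log|\mathcal A|$ whenever $\mathcal A$ is non-empty.

For (i), at most $K(N-1)\log N$ edges do not contain a given face $Q$. Hence at least $K\log N\ge K$ edges contain it. Deleting a fixed vertex of $Q$ from these edges gives distinct faces, so $N\ge K$.

For (ii), suppose that $x$ faces contain $A$ and $y$ faces contain $A+v$. The map $e\mapsto e-v$ shows that at most $x$ edges contain $A+v$. Each of them has $r$ faces, so (i) and double counting give $Ky\le rx$.

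For (iii), we have $e(\mathcal A)\le K\sigma N\max\{\log(\sigma N),0\}$ and $e(\mathcal B)\le K(1-\sigma)N\log N$. Therefore
\[
e(G)-e(\mathcal A)-e(\mathcal B)\ge K\sigma N\min\{\log(1/\sigma),\log N\}\ge\tfrac12K\sigma N\log(1/\sigma),
\]
where the last step uses $\sigma\ge N^{-2}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:residues} and~\ref{thm:blowup}}\label{sec:proof}

Let $r\ge3$, and let $G$ be an $r$-partite $r$-graph with $N$ faces and parts $V_1,\dots,V_r$, whose indices are read modulo $r$. We use the following auxiliary digraph, which records the current face of a tight path together with a counter modulo $rm$.

\begin{defn}[The digraph $\Gamma_m(G)$]
A \emph{state} is a pair $\alpha=(Q,j)$, where $j\in\Z_{rm}$ and $Q$ is a face disjoint from $V_j$. We write $\phi(\alpha)=Q$. The digraph $\Gamma_m(G)$ is defined on the set of states as follows. For every edge $e=\{x_1,\dots,x_r\}$ of $G$, where $x_i\in V_i$, and every $j\in\Z_{rm}$, it has the arc
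\[
(e-x_j,\,j)\longrightarrow(e-x_{j+1},\,j+1).
\]
We say that this arc \emph{adds} $x_j$ and \emph{drops} $x_{j+1}$.
\end{defn}

There are $M=mN$ states. The $rm$ arcs coming from an edge $e$ form a directed cycle through all the states whose face is contained in $e$, and different edges give different arcs. An arc is determined by its tail and the vertex it adds, and also by its head and the vertex it drops.

List the face of a state $(Q,j)$ in the order of the parts $V_{j+1},\dots,V_{j+r-1}$. An arc then removes the first vertex of the list and appends the added vertex. In this way, a directed walk of length $k\ge0$ from $\alpha$ to $\beta$ gives a sequence of $k+r-1$ vertices of $G$. This sequence begins with $\phi(\alpha)$ and ends with $\phi(\beta)$, and any $r$ consecutive terms form an edge.

\begin{defn}[Proper walks]
A directed walk from $\alpha$ to $\beta$ is \emph{proper} if its sequence of vertices has no repetition. Its \emph{interior} is the set of vertices of the sequence that lie outside $\phi(\alpha)\cup\phi(\beta)$. We say that $\alpha$ \emph{reaches $\beta$ through} a set $U\subseteq V(G)$ if there is a proper walk from $\alpha$ to $\beta$ whose interior is contained in $U$.
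\end{defn}

\subsection{Reaching almost all states through a random set}

\begin{lemma}[Main lemma]\label{lem:main}
Let $r\ge3$, $m\ge1$ and $0<\eps,q<1$. Let $G$ be a $K$-maximal $r$-partite $r$-graph with $N$ faces, where
\begin{equation}\label{eq:K}
K\ge1000\,m\,(2/q)^r\eps^{-2}\log\log N.
\end{equation}
Let $\alpha$ be a state of $\Gamma_m(G)$ and let $U$ be a $q$-random subset of $V(G)$. Then, with probability at least $1-\eps$, the state $\alpha$ reaches more than $(1-\eps)M$ states through $U$. In particular, if $\beta$ is a uniformly random state independent of $U$, then $\alpha$ reaches $\beta$ through $U$ with probability at least $1-2\eps$.
\end{lemma}

The rest of this subsection is devoted to the proof. Since $\log\log N\ge\log\log3>0.09$, inequality~\eqref{eq: K} and Lemma~\ref{lem:expansion}(i) give
\begin{equation}\label{eq:large}
N\ge K\ge100m/\eps.
\end{equation}
In particular, $N\ge100$ and $M\le N^2$.

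Put $F=\phi(\alpha)$, and let $R(U)$ be the set of states that $\alpha$ reaches through $U$. The set $R(U)$ is increasing in $U$. Moreover, whether $\beta\in R(U)$ does not depend on which vertices of $F\cup\phi(\beta)$ belong to $U$. We may therefore restrict attention to sets $U$ containing $F$. Let $U_p$ be the union of $F$ and a $p$-random subset of $V(G)\setminus F$, and define
\[
L(U)=\{\beta\in R(U):\phi(\beta)\subseteq U\},\qquad \ell(U)=|L(U)|.
\]
These are also increasing in $U$. The walk of length zero shows that $\alpha\in L(U)$, so $1\le\ell(U)\le M$.

\begin{claim}\label{cl:extend}
Suppose that an arc $\beta\to\gamma$ adds $v\notin F$ and drops $u$. If $\beta\in R(U-v)$, then $\gamma\in R(U+u)$.
\end{claim}

\begin{proof}
Take a proper walk from $\alpha$ to $\beta$ with interior in $U-v$. It does not use $v$, because $v\notin F\cup\phi(\beta)$. Hence it remains proper when we append the arc. The only vertex that can join the interior is $u$.
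\end{proof}

For a real number $\tau\ge1$, let
\[
S_\tau(U)=\{\beta\in R(U):\ell(U\cup\phi(\beta))\le\tau\}.
\]
Let $b_\tau(U)$ be the number of arcs that leave $S_\tau(U)$ and add a vertex outside $F$. We first bound this number from below, using expansion.

\begin{claim}\label{cl:many}
Let $\tau=M/2^i\ge1$, where $i\ge0$ is an integer. If $|R(U)|\le(1-\eps)M$ and $\tau/2<\ell(U)\le\tau$, then
\[
b_\tau(U)\ge\frac{\eps K}{32m}(i+1)\tau.
\]
\end{claim}

\begin{proof}
Write $S=S_\tau(U)$ and $s=|S|$. Since $\ell(U)\le\tau$, we have $L(U)\subseteq S\subseteq R(U)$. Hence $s\ge1$ and $\tau/2<s\le(1-\eps)M$.

Let $\mathcal A$ be the set of faces all of whose $m$ states lie in $S$, and let $\mathcal B$ be the set of faces none of whose states do. These sets satisfy the assumptions of Lemma~\ref{lem:expansion}(iii) with $\sigma=s/M\ge N^{-2}$. If an edge has a face outside $\mathcal A$ and a face outside $\mathcal B$, then its directed cycle meets both $S$ and the complement of $S$, so it contains an arc leaving $S$. Thus the number of arcs leaving $S$ is at least
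\[
\frac{K}{2m}\,s\log\frac Ms\ge\frac{\eps K}{4m}\,s\left(1+\log\frac Ms\right),
\]
where we used $\log(M/s)\ge\eps$.

As $F$ has at most one vertex in each part, at most $s$ of these arcs add a vertex of $F$. By \eqref{eq:large}, this is at most half of the bound above. Finally, $x(1+\log(M/x))$ is increasing on $(0,M]$, so
\[
b_\tau(U)\ge\frac{\eps K}{8m}\cdot\frac\tau2\bigl(1+(i+1)\log2\bigr)\ge\frac{\eps K}{32m}(i+1)\tau.\qedhere
\]
\end{proof}

Next we bound $b_\tau(U_p)$ from above in expectation. We use the Margulis--Russo formula~\cite{Mar,Rus}: for every real-valued function $g$ on the subsets of $V(G)$ containing $F$,
\begin{equation}\label{eq:russo}
\frac{d}{dp}\E\,g(U_p)=\sum_{z\in V(G)\setminus F}\E\bigl[g(U_p+z)-g(U_p-z)\bigr].
\end{equation}
This is the chain rule, since the expectation is multilinear in the inclusion probabilities of the individual vertices. We apply it to $g=\psi_\tau\circ\ell$, where $\psi_\tau$ is the non-decreasing function
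\[
\psi_\tau(x)=\begin{cases}x,&\text{if }x\le\tau,\\ 2\tau,&\text{if }x>\tau.\end{cases}
\]
The jump at $\tau$ will pay for the arcs created by the truncation.

\begin{claim}\label{cl:few}
For all $\tau\ge1$ and $0<p<1$,
\[
\E\,b_\tau(U_p)\le\frac{2}{p^{r-1}}\cdot\frac{d}{dp}\E\,\psi_\tau(\ell(U_p)).
\]
\end{claim}

\begin{proof}
Let $W\supseteq F$ and $z\notin W$. We say that a state $\delta$ is \emph{charged to $(W,z)$} if $\phi(\delta)\subseteq W$ and one of the following holds:
\begin{itemize}
\item[(a)] $\delta\in R(W)$ and $\ell(W)\le\tau<\ell(W+z)$;
\item[(b)] $\delta\in R(W+z)\setminus R(W)$ and $\ell(W+z)\le\tau$.
\end{itemize}
For a fixed pair $(W,z)$, only one of these alternatives can occur. Under (a), the number of charged states is $\ell(W)\le2\tau-\ell(W)$. Under (b), all charged states belong to $L(W+z)\setminus L(W)$. So in every case
\begin{equation}\label{eq:charge}
|\{\delta:\delta\text{ is charged to }(W,z)\}|\le\psi_\tau(\ell(W+z))-\psi_\tau(\ell(W)).
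\end{equation}

Given $U\supseteq F$, call a pair $(\delta,z)$ with $z\notin F\cup\phi(\delta)$ a \emph{witness for $U$} if $\delta$ is charged to $((U\cup\phi(\delta))-z,\,z)$. Consider an arc $\beta\to\gamma$ counted by $b_\tau(U)$. Suppose that it adds $v$ and drops $u$, and let $e=\phi(\beta)+v=\phi(\gamma)+u$. We know that $v\notin F$, that $\beta\in R(U)$ and that $\ell(U\cup\phi(\beta))\le\tau$. We show that $(\beta,v)$ or $(\gamma,u)$ is a witness for $U$.

\smallskip
\emph{Case 1: $\ell(U\cup e)>\tau$.} Put $W=U\cup\phi(\beta)$. Then $\ell(W)\le\tau<\ell(W+v)$, so $v\notin W$, and $\beta$ is charged to $(W,v)$ by (a).

\smallskip
\emph{Case 2: $\beta\notin R(U-v)$.} Then $v\in U$. Put $W=(U\cup\phi(\beta))-v$. Inserting the vertices of $\phi(\beta)$ does not affect whether $\beta$ is reached, so $\beta\in R(W+v)\setminus R(W)$. Since $\ell(W+v)=\ell(U\cup\phi(\beta))\le\tau$, the state $\beta$ is charged to $(W,v)$ by (b).

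\smallskip
\emph{Case 3: $\ell(U\cup e)\le\tau$ and $\beta\in R(U-v)$.} We have $\ell(U\cup\phi(\gamma))\le\tau$ and $\gamma\notin S_\tau(U)$, so $\gamma\notin R(U)$. On the other hand, $\gamma\in R(U+u)$ by Claim~\ref{cl:extend}. Hence $u\notin U$, and in particular $u\notin F$. Put $W=U\cup\phi(\gamma)$, so that $u\notin W$ and $W+u=U\cup e$. Then $\gamma\in R(W+u)\setminus R(W)$, and $\gamma$ is charged to $(W,u)$ by (b).

\smallskip
A pair $(\delta,z)$ arises in this way from at most two arcs: the one with tail $\delta$ that adds $z$, and the one with head $\delta$ that drops $z$. Therefore $b_\tau(U)$ is at most twice the number of witnesses for $U$.

Now fix $\delta$ and $z\notin F\cup\phi(\delta)$. The set $U_p\cup\phi(\delta)$ is distributed as $U_p$ conditioned on the event $\phi(\delta)\subseteq U_p$. This event has probability at least $p^{r-1}$, so
\[
\Prob\bigl((\delta,z)\text{ is a witness for }U_p\bigr)\le\frac1{p^{r-1}}\,\Prob\bigl(\delta\text{ is charged to }(U_p-z,z)\bigr).
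\]
Summing over $\delta$ and $z$ and using \eqref{eq:charge}, we obtain
\[
\E\,b_\tau(U_p)\le\frac2{p^{r-1}}\sum_{z\notin F}\E\bigl[\psi_\tau(\ell(U_p+z))-\psi_\tau(\ell(U_p-z))\bigr].
\]
The claim follows from \eqref{eq:russo}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $h(p)=\Prob(|R(U_p)|\le(1-\eps)M)$. We must show that $h(q)\le\eps$. For $0\le i\le I=\lfloor\log_2M\rfloor$, put $\tau_i=M/2^i$ and
\[
h_i(p)=\Prob\bigl(|R(U_p)|\le(1-\eps)M\text{ and }\tau_i/2<\ell(U_p)\le\tau_i\bigr).
\]
As $1\le\ell(U_p)\le M$, we have $h=\sum_{i=0}^Ih_i$. For $q/2\le p\le q$, Claims~\ref{cl:many} and~\ref{cl:few} give
\[
h_i(p)\le\frac{64m(2/q)^{r-1}}{\eps K(i+1)\tau_i}\cdot\frac d{dp}\E\,\psi_{\tau_i}(\ell(U_p)).
\]
Since $0\le\psi_{\tau_i}(\ell(U_p))\le2\tau_i$, integration yields
\[
\int_{q/2}^qh_i(p)\,dp\le\frac{128m(2/q)^{r-1}}{\eps K(i+1)}.
\]
Using $M\le N^2$ and $N\ge100$, we have
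\[
\sum_{i=0}^I\frac1{i+1}\le1+\log(1+2\log_2N)\le3\log\log N.
\]
Finally, $h$ is non-increasing, so \eqref{eq:K} implies that
\[
h(q)\le\frac2q\int_{q/2}^qh(p)\,dp\le\frac{384m(2/q)^r\log\log N}{\eps K}\le\eps.\qedhere
\]
\end{proof}

\subsection{Closing a tight cycle}

\begin{proof}[Proof of Theorem~\ref{thm:residues}]
Let $H$ be the given $r$-graph. A random partition of the vertices gives an $r$-partite subgraph $H'$ with at least $\frac{r!}{r^r}e(H)$ edges. Let $G$ be a $K$-maximal subgraph of $H'$ with $K\ge\kappa(H')$. Since $|\partial G|\le|\partial H'|\le|\partial H|$, we have
\[
K\ge\frac{r!}{r^r}\,Cm\log\log|\partial G|.
\]
If $C$ is large enough in terms of $r$, then $K\ge10r^2$, and Lemma~\ref{lem:main} applies to $G$ with $q=1/2$ and $\eps=1/10$.

Independently choose a uniformly random partition $V(G)=U\cup U'$ and two uniformly random states $\alpha,\beta$ of $\Gamma_m(G)$. Write $\alpha=(Q,j)$ and put $\alpha'=(Q,j+ra)$. Then $\alpha'$ is also a uniformly random state, independent of $\beta$ and of the partition. By Lemma~\ref{lem:main}, each of the following events fails with probability at most $1/5$:
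\begin{itemize}
\item[(i)] $\alpha$ reaches $\beta$ through $U$;
\item[(ii)] $\beta$ reaches $\alpha'$ through $U'$.
\end{itemize}
By Lemma~\ref{lem:expansion}(ii) with $A=\emptyset$, the faces $Q$ and $\phi(\beta)$ intersect with probability at most $r^2/K\le1/10$. Hence there is an outcome in which these faces are disjoint and both (i) and (ii) hold.

Take the two proper walks given by (i) and (ii). Consider the cyclic sequence consisting of $Q$, the interior of the first walk, $\phi(\beta)$ and the interior of the second walk, each in the order in which it is traversed. These four sets are pairwise disjoint. The two faces have $r-1$ vertices each, so any $r$ cyclically consecutive vertices are consecutive in one of the two walks, and hence form an edge. The sequence has at least $2r-2>r$ vertices, so it is a tight cycle. Its length is the total number of arcs in the two walks. Every arc increases the counter by one, so this length is congruent to $ra$ modulo $rm$, as required.
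\end{proof}

\subsection{Finding a blow-up of a subdivision}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $G_0$ be the given graph, where $C$ is sufficiently large in terms of $r$ and $t$. We will apply Lemma~\ref{lem:main} to a $2r$-graph whose edges are copies of $K_{r,r}$ in $G_0$.

The average degree $d$ of $G_0$ is at least $2r$. For an $r$-set $A$ of vertices, let $c(A)$ be the number of its common neighbours. By convexity, the average of $c(A)$ over all $r$-sets is at least
\[
n\binom dr\Big/\binom nr\ge n\left(\frac d{2n}\right)^r\ge\lambda,\qquad\text{where }\lambda=C^r\log n\log\log n.
\]
Put $T_j=\sum_A\binom{c(A)}j$. Both $c-r+1$ and $\binom c{r-1}$ are non-decreasing functions of the integer $c\ge0$, so Chebyshev's sum inequality gives
\[
rT_r=\sum_A(c(A)-r+1)\binom{c(A)}{r-1}\ge(\lambda-r+1)T_{r-1}\ge\frac\lambda2T_{r-1}>0.
\]

Partition $V(G_0)$ uniformly at random into $V_1,\dots,V_{2r}$. A \emph{block} is a transversal of $V_1,\dots,V_r$ or a transversal of $V_{r+1},\dots,V_{2r}$. Let $H$ be the $2r$-partite $2r$-graph whose edges are the unions of two blocks, one of each kind, that are completely joined in $G_0$. Fix a partition for which $e(H)\ge(2r)^{-2r}T_r$. Every face of $H$ consists of a unique block and $r-1$ of its common neighbours, so $|\partial H|\le T_{r-1}\le n^{2r}$. Hence $H$ has a $K$-maximal subgraph $G$ with
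\[
K\ge\kappa(H)\ge\frac{\lambda}{(2r)^{2r+2}\log n}=\frac{C^r\log\log n}{(2r)^{2r+2}}.
\]
As $|\partial G|\le n^{2r}$ and $C$ is large, we have $K\ge40r^2t^4$, and Lemma~\ref{lem:main} applies to $G$ with uniformity $2r$, with $m=1$ and with $q=\eps=1/(10rt^4)$. Since $m=1$, we identify states with faces.

Choose $t$ independent uniformly random faces of $G$, and let $A_1,\dots,A_t$ be their blocks. Given these blocks, choose a uniformly random face $Q_{ij}$ containing $A_i$, independently for each ordered pair $i\ne j$. Each $Q_{ij}$ is then a uniformly random face, and faces with different first indices are independent. Independently of these choices, form disjoint random sets $U_{ij}$ for $i<j$, by placing each vertex in any given one of them with probability $q$. Each of the following events fails with probability at most $1/10$.
\begin{itemize}
\item[(i)] Faces $Q_{ij}$ with different first indices are disjoint, and $Q_{ij}\cap Q_{ik}=A_i$ whenever $j\ne k$. Indeed, there are at most $t^4$ pairs to consider. By Lemma~\ref{lem:expansion}(ii) with $A=\emptyset$ or $A=A_i$, each pair fails with probability at most $4r^2/K$.
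\item[(ii)] None of the faces $Q_{ij}$ meets any of the sets $U_{kl}$. Indeed, the faces cover at most $2rt^2$ vertices, and each vertex lies in some $U_{kl}$ with probability at most $qt^2/2$.
\item[(iii)] For all $i<j$, the face $Q_{ij}$ reaches $Q_{ji}$ through $U_{ij}$. Indeed, by Lemma~\ref{lem:main}, each pair fails with probability at most $2\eps$.
\end{itemize}
Fix an outcome in which all three events hold.

For $i<j$, the vertex sequence of the walk in (iii) visits the parts $V_1,\dots,V_{2r}$ in cyclic order. Its segment from $A_i$ to $A_j$ therefore splits into disjoint blocks. Two consecutive blocks form an edge of $G$, so they are completely joined in $G_0$. This gives the $r$-blow-up of a path from $A_i$ to $A_j$, whose internal blocks lie in
\[
(Q_{ij}\setminus A_i)\cup U_{ij}\cup(Q_{ji}\setminus A_j).
\]
By (i) and (ii), these $\binom t2$ sets and the blocks $A_1,\dots,A_t$ are pairwise disjoint. Thus the paths together form the $r$-blow-up of a subdivision of $K_t$.
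\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have shown that $f_r(n)=n^{r-1}(\log n)^{1+o(1)}$ for every $r\ge3$. The exact order of magnitude remains open, since a factor of $(\log\log n)^2$ separates Theorem~\ref{thm:main} from \eqref{eq:lower}. The factor $\log\log n$ in our bound comes from the harmonic sum in the proof of Lemma~\ref{lem:main}: the reached set expands more slowly as it fills the digraph. To remove it, one may need to close a cycle well before half of the states have been reached.

\begin{problem}
Is it true that $f_r(n)=\Theta(n^{r-1}\log n/\log\log n)$ for every $r\ge3$?
\end{problem}

Brada\v{c}, Methuku and Sudakov~\cite{BMS} ask whether any logarithmic factor is needed for $2$-blow-ups of cycles. Theorem~\ref{thm:blowup} lowers this factor from $(\log n)^{7/2}$ to $(\log n\log\log n)^{1/2}$, but does not settle the question. Our proof uses only the density of the hypergraph formed by the copies of $K_{r,r}$. By \eqref{eq:lower}, the general bound for tight cycles cannot be improved enough to lower the power of $\log n$ further in this way. Further progress should therefore use more of the structure of the graph, for instance that it contains no $K_{2r,2r}$, which is the $r$-blow-up of a four-cycle.

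\end{document}
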